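\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\WF}{\operatorname{WF}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Saturation via resonant interactions]{Saturation on compact manifolds via resonant interactions, and exact controllability of nonlinear Schr\"odinger equations at polynomial cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger equations with an odd power nonlinearity on any closed manifold of dimension at least two. We prove that small smooth states can be joined exactly, in any time, by a smooth force supported in an arbitrary open set. No geometric control condition is assumed, and the statement is false for the linear equation. We also prove that finitely many profiles give approximate controllability at a cost that is polynomial in the precision, the time and the size of the data. Together, the two forces give small-time global exact controllability at polynomial cost. As an application, we bound from below the hitting probabilities of the randomly forced equation.
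\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We study how far a nonlinearity can spread the action of a degenerate force. Throughout, $(M,g)$ is a smooth compact connected Riemannian manifold without boundary, of dimension $d\ge2$. We fix $W\in C^\infty(M;\R)$, $\kappa\in\R\setminus\{0\}$ and an odd integer $p=2q+1\ge3$, and consider
\begin{equation}\label{eq:NLS}
i\partial_tu=Au+\kappa F(u)+f,\qquad A:=-\Delta_g+W,\qquad F(u):=|u|^{p-1}u.
\end{equation}
The equation may be focusing or supercritical. We set $\Lambda:=(A+1+\|W\|_{L^\infty})^{1/2}$ and $\|u\|_k:=\|\Lambda^ku\|_{L^2}$. All Sobolev indices are integers. For $k>d/2$, equation \eqref{eq:NLS} is locally well posed in $H^k$. A solution continues, and keeps any higher regularity of its data, as long as its $H^k$ norm stays bounded.

Buffe, Duca and Parada \cite{BDP26} proved that \eqref{eq:NLS} is small-time approximately controllable when $f$ takes values in the span of $1$ and the coordinates of an embedding of $M$. Their theorem leaves two questions: what this control costs, and how little must be added to reach the target exactly. We show that the cost is polynomial, and that an arbitrarily small force in an arbitrarily small open set is enough. For small data, this second force needs no help from the first.

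\subsection{Saturation: forces supported in an open set}
The linear equation is exactly controllable from an open set $\omega$ that meets every geodesic \cite{Leb92}. Without this geometric control condition it may miss even small smooth targets. For example, let $M=\mathbb S^d$ and $W=0$, and let $\overline\omega$ avoid the great circle $x_1^2+x_2^2=1$. The normalized eigenfunctions $\phi_n=c_n(x_1+ix_2)^n$ are $O(e^{-cn})$ on $\omega$. If $\kappa=0$, a state reached from $0$ with $f\in L^1(0,T;L^2(\omega))$ therefore has coefficients $O(e^{-cn})$ along the $\phi_n$. In particular, no nonzero multiple of the smooth function $\sum e^{-\sqrt n}\phi_n$ can be reached.

Our first result says that the nonlinearity removes every obstruction of this kind.

\begin{theorem}[Exact controllability from any open set]\label{th:local}
Let $\omega\subset M$ be a nonempty open set and let $k>d/2$. There exist $\sigma\ge k$ and $a,\theta,c,C>0$ with the following property. Let $T\in(0,1]$ and let $u_0,u_1\in H^\sigma$ satisfy
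\[\mathsf e:=\|u_0\|_\sigma+\|u_1\|_\sigma\le cT^a.\]
Then there is $f\in C^k_c((0,T)\times\omega)$, with $\|f\|_{C^k}\le C\mathsf e^\theta$, such that the solution of \eqref{eq:NLS} with $u(0)=u_0$ belongs to $C([0,T];H^k)$ and satisfies $u(T)=u_1$. If $u_0$ and $u_1$ are smooth, then $f$ and $u$ are smooth.
\end{theorem}

The admissible size of the data is polynomial in $T$. For comparison, the $L^2$ cost of fast controls for the linear equation is at least $e^{c/T}$ whenever $\omega$ is not dense \cite{Mil04}.

The proof is given in Section~\ref{sec:exact}. It uses a saturation of open sets instead of function spaces. For an open set $\Omega$, define
\begin{equation}\label{eq:S}
\mathcal S(\Omega):=\left\{x\in M:\ \begin{aligned}&\text{for some orthonormal }e,e'\in T_xM,\text{ the four half-geodesics}\\&\exp_x(\pm te),\ \exp_x(\pm te'),\ t>0,\text{ all meet }\Omega\end{aligned}\right\}.
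\end{equation}
Suppose that wave packets can be created and destroyed in $\Omega$. We send three of them through a point $x\in\mathcal S(\Omega)$, with momenta at three corners of a rectangle. Their collision produces any prescribed packet at the fourth corner, and the three packets are destroyed when they return to $\Omega$. Hence packets can be created and destroyed in $\mathcal S(\Omega)$ as well. Poincar\'e recurrence shows that finitely many iterations of $\mathcal S$ exhaust $M$. This yields an approximate inverse of high order with polynomial losses, and a Nash--Moser iteration makes it exact.

\subsection{Saturation: finite-dimensional forces}
Let $V=(V_1,\dots,V_m):M\to\R^m$ be a smooth embedding, and let
\[E:=\operatorname{span}_\C\{1,V_1,\dots,V_m\}\]
be the control space of \cite{BDP26}, equipped with the $L^2$ norm.

\begin{theorem}[Polynomial cost]\label{th:cost}
For every $k>d/2$ there is $C>0$ with the following property. Let $R\ge1$, $\eps,T\in(0,1]$ and $\|u_0\|_{k+2},\|u_1\|_{k+2}\le R$. Then there exist $T'\in(0,T]$ and $\eta\in C^\infty_c((0,T');E)$ such that
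\begin{equation}\label{eq:cost}
\|\eta\|_{L^\infty}\le\Big(\frac{CR}{\eps T}\Big)^{C},
\end{equation}
and the solution of \eqref{eq:NLS} with $f=\eta$ and $u(0)=u_0$ exists on $[0,T']$ and satisfies $\|u(T')-u_1\|_k<\eps$.
\end{theorem}

The usual saturation scheme nests one large-amplitude limit inside another, and its depth grows with the frequency to be reached. The proof in Section~\ref{sec:cost} has bounded depth. A rapidly rotating control generates the phases $e^{iK\cdot V}$, and the target is written as a Fourier sum in these phases.

\subsection{Application to global exact controllability}
Combining the two theorems removes the smallness assumption.

\begin{theorem}[Global exact controllability at polynomial cost]\label{th:global}
Let $\omega\subset M$ be a nonempty open set and let $k>d/2$. There exist $\sigma\ge k$ and $C>0$ with the following property. Let $R\ge1$, $\eps,T\in(0,1]$ and $\|u_0\|_\sigma,\|u_1\|_\sigma\le R$. Then there are $\eta\in C_c^\infty((0,T);E)$ satisfying \eqref{eq:cost} and $f_\omega\in C^k_c((0,T)\times\omega)$ with $\|f_\omega\|_{C^k}\le\eps$ such that the force $f=\eta+f_\omega$ steers $u_0$ exactly to $u_1$ in time $T$. If $u_0$ and $u_1$ are smooth, so are the force and the solution.
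\end{theorem}

The term $f_\omega$ cannot be dropped. If $f=\eta$ and $u_0=0$, a bound on $\|\eta\|_{L^1}+\sup_t\|u(t)\|_k$ controls every Sobolev norm of $u(T)$. The reachable set thus lies in a countable union of compact subsets of $C^\infty(M)$, and is meagre; compare \cite{Shi08}.

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\hline
\textbf{Force}&\textbf{Data}&\textbf{Conclusion}&\textbf{Cost}&\textbf{Result}\\
\hline
supported in $\omega$&of size $\mathsf e\le cT^a$&exact&$C\mathsf e^\theta$&Theorem \ref{th:local}\\
$E$-valued&arbitrary size&approximate&polynomial&Theorem \ref{th:cost}\\
sum of both&arbitrary size&exact&polynomial&Theorem \ref{th:global}\\
\hline
\end{tabular}
\vspace{1mm}
\caption{Small-time controllability of \eqref{eq:NLS} on an arbitrary closed manifold.}
\end{table}

The results known to us on exact controllability of \eqref{eq:NLS} from an open set all rest on that of the linear equation. This is the case under the geometric control condition \cite{DGL06,Lau10,Loy25} and on rectangles and tori \cite{RZ10}; see the survey \cite{Lau14}. The linear equation is controllable from every open set on flat tori \cite{AM14} and on negatively curved surfaces \cite{DJN22}, but, as we saw, not in general. With bilinear controls, small-time global exact controllability was recently obtained on the circle \cite{Ner26} and for singular control potentials \cite{BDR26}.

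Control by finitely many profiles goes back to Agrachev and Sarychev \cite{AS06}. It was adapted to the cubic Schr\"odinger equation on tori in \cite{Sar12}, and to general manifolds in \cite{BDP26}. We know of no earlier polynomial bound on its cost.

Several ideas below are borrowed. Recovering missing directions by a power series expansion is due to Coron and Cr\'epeau \cite{CC04}; see also \cite{CGR10} for a cubic coupling. Beauchard \cite{Bea05} used the Nash--Moser method for the control of Schr\"odinger equations, and the use of shrinking time intervals with growing frequency cut-offs follows \cite{LR95}. Resonant rectangles drive the cascade of \cite{CKSTT10}. That interacting waves emit new waves is classical \cite{Bea83}, and is a basic tool in inverse problems \cite{KLU18}. The closest use is \cite{LOSST}, where Schr\"odinger beams cross at a right angle, under a geometric admissibility assumption. Control through phases appears in \cite{DN}, and Fourier synthesis along a path is the excitation principle of magnetic resonance imaging \cite{PNM89}.

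\subsection{Random forcing}
The estimate behind Theorem~\ref{th:cost} is stable under perturbations of the force. This gives a quantitative form of irreducibility for white noise.

\begin{corollary}\label{cor:random}
Let $f=\partial_t\mathcal B$, where $\mathcal B$ is a standard Brownian motion in $E$. In the setting of Theorem~\ref{th:cost}, the solution starting from $u_0$ enters the $H^k$ ball of radius $\eps$ around $u_1$ by time $T$ with probability at least $\exp\big(-(CR/\eps T)^C\big)$.
\end{corollary}

\subsection{Open questions}
\begin{itemize}
\item We do not prove that the localized force alone controls large data on every manifold. This would require packets of large amplitude that cross caustics.
\item Our exponents are far from optimal. What are the best values of $\sigma$ and $\theta$ in Theorem~\ref{th:local}, and the best power in \eqref{eq:cost}?
\item Does Theorem~\ref{th:local} hold on manifolds with boundary, for instance on a Dirichlet disc?
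\end{itemize}

\section{Saturation of open sets}\label{sec:geometry}

\subsection{Exhaustion of the manifold}
The set $\mathcal S(\Omega)$ in \eqref{eq:S} is open and contains $\Omega$. Set $\Omega_0:=\omega$ and $\Omega_{\ell+1}:=\mathcal S(\Omega_\ell)$.

\begin{proposition}\label{prop:exhaust}
There is $\ell$ such that $\Omega_\ell=M$.
\end{proposition}

\begin{proof}
Let $\Omega:=\bigcup_\ell\Omega_\ell$, so that $\mathcal S(\Omega)=\Omega$. By compactness it suffices to prove $\Omega=M$. Let $G$ be the open set of unit tangent vectors whose forward half-geodesic meets $\Omega$.

We claim that $-v\in G$ for almost every $v\in G$. Let $G_n$ be the set of vectors whose geodesic meets $\Omega$ during $(0,n)$. By Poincar\'e recurrence, the orbit of almost every $v\in G_n$ lies in $G_n$ at some time $t<-n$. Its geodesic then meets $\Omega$ at a negative time, which proves the claim.

Suppose $\Omega\ne M$. Since $M$ is connected, some $y\in\Omega$ is closer to $M\setminus\Omega$ than the injectivity radius. A nearest point $x_0\in M\setminus\Omega$ lies on the boundary of a geodesic ball contained in $\Omega$. As $d\ge2$, there is an orthonormal pair at $x_0$ pointing strictly into this ball. Hence the open set
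\[\mathcal O:=\{(x,e,e'):\ e,e'\in G\cap T_xM,\ e\perp e'\}\]
of orthonormal pairs projects onto a neighbourhood $\mathcal N$ of $x_0$.

The maps $(x,e,e')\mapsto(x,e)$ and $(x,e,e')\mapsto(x,e')$ are submersions onto the unit sphere bundle. By the claim, $-e,-e'\in G$ for almost every element of $\mathcal O$. By Fubini's theorem, almost every point of $\mathcal N$ lies in $\mathcal S(\Omega)=\Omega$. Using polar coordinates at $x_0$, we deduce that almost every unit vector at $x_0$ lies in $G$. Therefore $x_0\in\mathcal S(\Omega)=\Omega$, a contradiction.
\end{proof}

\subsection{Thin rectangles}
We identify vectors and covectors. A \emph{ray} is an integral curve $\gamma(s)=(x_\gamma(s),\xi_\gamma(s))$ of the Hamiltonian flow of $|\xi|^2$. Its position is $x_\gamma(s)=\exp_{x_\gamma(0)}(2s\xi_\gamma(0))$, and rays at rest are allowed. A time is \emph{regular} for a finite set $\Gamma$ of rays if their positions at that time are pairwise distinct. Distinct rays with the same position have different velocities, so a bounded interval contains only finitely many irregular times.

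Four momenta at the same point \emph{form a rectangle} if
\begin{equation}\label{eq:rect}
\xi_1=\xi_4+\alpha,\quad \xi_2=\xi_4+\alpha+\beta,\quad \xi_3=\xi_4+\beta,\qquad \alpha\perp\beta,\quad\alpha,\beta\ne0.
\end{equation}

\begin{lemma}\label{lem:gauss}
If $v,v'$ lie in a fixed bounded subset of $T_xM$ and $\exp_xv=\exp_xv'$, then
\[\big||v|^2-|v'|^2\big|\le C|v-v'|^3.\]
\end{lemma}

\begin{proof}
We may assume that $\varrho:=|v-v'|$ is small. Put $v_\lambda:=v+\lambda(v'-v)$ for $0\le\lambda\le1$. The closed curve $y(\lambda):=\exp_xv_\lambda$ lies in one chart of a fixed finite atlas. There $|y''|\le C\varrho^2$ and $\int_0^1y'=0$, so $|y'|\le C\varrho^2$. Let $\pi(v)$ be the covector at time $1$ of the geodesic with initial velocity $v$. By Gauss' lemma,
\[\tfrac12(|v'|^2-|v|^2)=\int_0^1\pi(v_\lambda)\cdot y'\,d\lambda=\int_0^1(\pi(v_\lambda)-\pi(v))\cdot y'\,d\lambda=O(\varrho^3).\qedhere\]
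\end{proof}

\begin{lemma}[Thin rectangles]\label{lem:thin}
Let $\Omega$ be open and $x\in\mathcal S(\Omega)$. Let $\Gamma$ be a finite set of rays for which every time in $[-r,r]$ is regular, and let $\gamma_4\in\Gamma$ pass through $x$ at time $0$. There are $r'\in(0,r)$ and rays $\gamma_1,\gamma_2,\gamma_3$ through $x$ at time $0$ such that:
\begin{enumerate}[(a)]
\item the momenta $\xi_j:=\xi_{\gamma_j}(0)$ satisfy \eqref{eq:rect};
\item $\gamma_1$ meets $\Omega$ during both $(-r,-r')$ and $(r',r)$, while $\gamma_2$ and $\gamma_3$ meet $\Omega$ during both $(-r',0)$ and $(0,r')$;
\item for $0<|s|\le r'$, no three rays of $\Gamma\cup\{\gamma_1,\gamma_2,\gamma_3\}$ have the same position.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e,e'$ be as in \eqref{eq:S}, and let $L$ be such that the four half-geodesics meet $\Omega$ before time $L$. Take $\alpha=\lambda e$ and $\beta=\mu e'$ in \eqref{eq:rect}. Fix $\lambda$ so large that $\gamma_1$ meets $\Omega$ during $(-r,0)$ and $(0,r)$, and that $c_0:=|\xi_1|^2-|\xi_4|^2>0$. Set $r':=L/\mu$ and let $\mu\to\infty$. The directions of $\xi_2$ and $\xi_3$ tend to $e'$, so (b) holds for large $\mu$.

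For large $\mu$, the rays of $\Gamma\cup\{\gamma_1\}$ have distinct positions when $0<|s|\le r'$. To prove (c), it remains to show that $\gamma_2$ and $\gamma_3$ do not meet at such a time. The vectors $2s\xi_2$ and $2s\xi_3$ are bounded uniformly in $\mu$, and $|\xi_2|^2-|\xi_3|^2=c_0$. If the rays met, Lemma~\ref{lem:gauss} would give $4s^2c_0\le C(2|s|\lambda)^3$. This is impossible once $r'$ is small.
\end{proof}

\section{Interaction of wave packets}\label{sec:packets}

\subsection{Semiclassical setting}
Set $t=hs$, with $0<h\le1$. Equation \eqref{eq:NLS} becomes
\begin{equation}\label{eq:semi}
Pu=-h^2(\kappa F(u)+f),\qquad P:=-ih\partial_s+h^2A.
\end{equation}
The principal symbol of $P$ is $\mathfrak p=\tau+|\xi|^2$, and the free flow is $U(s):=e^{-ishA}$. The \emph{lift} of a ray is the curve $(s,x_\gamma(s),-|\xi_\gamma|^2,\xi_\gamma(s))$ in $T^*(\R\times M)$.

Functions are now families depending on $h$ and possibly on other parameters. \emph{All estimates are uniform in these parameters}, and time ranges over bounded intervals. A family is \emph{tempered} if, for some $C$, its $C^j$ norm is $O(h^{-C-j})$ for every $j$. It is \emph{negligible} if all these norms are $O(h^\infty)$. Our families are tempered and microlocalized in a bounded set of frequencies. We write $\WF$ for the semiclassical wavefront set, which may meet the zero section, and $\equiv$ for equality up to a negligible family. We use the following standard facts; see \cite{Zwo12}, \cite[Appendix E]{DZ19} and \cite[Chapter 8]{GS13}.
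\begin{enumerate}[(W1)]
\item $\WF(\bar u)=-\WF(u)$ and $\WF(uv)\subset\WF(u)+\WF(v)$, with signs and sums taken in the fibres.
\item If $\WF(G)$ does not meet $\{\mathfrak p=0\}$, there is $u$ with $Pu\equiv G$ and $\WF(u)\subset\WF(G)$.
\item Fix finitely many rays, and let $Pu=G$. Suppose that $\WF(u(s_0))$ is within $\rho$ of the points $\gamma(s_0)$, and that $\WF(G)$ is within $\rho$ of the lifts. Then, as $\rho\to0$, $\WF(u(s))$ is within $o(1)$ of the points $\gamma(s)$, and $\WF(u)$ is within $o(1)$ of the lifts. This follows from Duhamel's formula, Egorov's theorem and the inclusion $\WF(u)\subset\WF(G)\cup\{\mathfrak p=0\}$.
\item Let $S(\zeta,\eta)$ be real with $\det\partial_\zeta\partial_\eta S\ne0$, and let $b$ be a classical symbol with small compact support, elliptic at $(\zeta_0,\eta_0)$. The operator with kernel $h^{-d/2}e^{iS/h}b$ quantizes the canonical map $(\eta,-\partial_\eta S)\mapsto(\zeta,\partial_\zeta S)$. Near the point corresponding to $(\zeta_0,\eta_0)$, it has a microlocal inverse, which quantizes the inverse map.
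\end{enumerate}

Fix an integer $J$ and a real indeterminate $\eps$. A \emph{formal} state or control is a polynomial $\sum_{j=1}^J\eps^ju_j$ whose coefficients are families. The \emph{formal solution} solves \eqref{eq:semi} modulo $\eps^{J+1}$. It is computed recursively, since the coefficient of $\eps^j$ in $F(u)$ involves only $u_1,\dots,u_{j-1}$. Its coefficients are tempered, and negligible changes of the data change it negligibly. We write $O(\eps^n)$ when the coefficients of degree less than $n$ are negligible. The same recursion shows:
\begin{equation}\label{eq:lin}
\parbox{0.85\textwidth}{if the initial state and the control are changed by $O(\eps^n)$, the solution changes by the corresponding solution of the linear equation, up to $O(\eps^{n+1})$.}
\end{equation}

Let $s$ be regular for $\Gamma$. A family or a formal state is \emph{$\rho$-close to $\Gamma$ at time $s$} if its wavefront sets lie within $\rho$ of the points $\gamma(s)$, $\gamma\in\Gamma$. For small $\rho$, cut-offs in $x$ split such a state into \emph{components} $u^\gamma$. We call $u^\gamma$ \emph{free on $[s_0,s_1]$} if, for every $n$,
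\[u^\gamma(s_0)=O(\eps^n)\quad\Longrightarrow\quad u^\gamma(s_1)=U(s_1-s_0)u^\gamma(s_0)+O(\eps^{n+1}).\]
Below, $o(1)$ tends to zero with $\rho$. It depends on the rays, the times and $J$, but not on the families.

\subsection{Propagation through collisions}

\begin{lemma}[Propagation]\label{lem:prop}
Let $s_0<s_1$ be regular for $\Gamma$. Assume that whenever more than two rays share a position during $[s_0,s_1]$, there are exactly four and their momenta form a rectangle. Let $u(s_0)$ be $\rho$-close to $\Gamma$, and let the wavefront sets of the control be within $\rho$ of the lifts. Then:
\begin{enumerate}[(i)]
\item $u(s_1)$ is $o(1)$-close to $\Gamma$, and on $[s_0,s_1]$ the solution is negligible outside an $o(1)$-neighbourhood of the graphs of the curves $x_\gamma$;
\item if $\gamma$ takes part in no rectangle, and the control is microlocalized within $\rho$ of the lifts of the other rays, then $u^\gamma$ is free.
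\end{enumerate}
\end{lemma}

\begin{proof}
We work on a slightly larger interval containing no new irregular time. Let $\Sigma_j$ be the compact set of points
\[\Big(s,x,-\sum\ell_\gamma|\xi_\gamma|^2,\sum\ell_\gamma\xi_\gamma(s)\Big),\qquad\ell_\gamma\in\mathbb Z,\quad\sum\ell_\gamma=1,\quad\sum|\ell_\gamma|\le j,\]
where the sums run over the rays located at $x$ at time $s$. The set $\Sigma_1$ is the union of the lifts, and $Z_j:=\Sigma_j\setminus\Sigma_1$ is a finite set lying over the irregular times.

The set $Z_j$ does not meet $\{\mathfrak p=0\}$. Indeed, when two rays with momenta $\xi$ and $\xi+\alpha$ meet, the combination with momentum $\xi+\ell\alpha$ has $\mathfrak p=(\ell^2-\ell)|\alpha|^2$. For a rectangle, the combination with momentum $\xi_4+\ell\alpha+\ell'\beta$ has
\begin{equation}\label{eq:nonres}
\mathfrak p=(\ell^2-\ell)|\alpha|^2+(\ell'^2-\ell')|\beta|^2.
\end{equation}
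These expressions vanish only when $\ell,\ell'\in\{0,1\}$, that is, on $\Sigma_1$.

We prove by induction that $\WF(u_j)$ is within $o(1)$ of $\Sigma_j$, and that $u_j(s_1)$ is $o(1)$-close to $\Gamma$. The coefficient of $\eps^j$ in $F(u)$ is a sum of products $u_{j_1}\bar u_{j_2}\cdots u_{j_p}$ with $j_1+\dots+j_p=j$. In the fibres we have $\Sigma_{j_1}-\Sigma_{j_2}+\dots+\Sigma_{j_p}\subset\Sigma_j$. By (W1) and compactness, $\WF(Pu_j)$ is within $o(1)$ of $\Sigma_j$.

Split $Pu_j=G'+G''$, with $G'$ microlocalized near $Z_j$ and $G''$ near $\Sigma_1$. By (W2), $G'\equiv Pu'$ for some $u'$ microlocalized near $Z_j$. In particular, $u'$ is negligible near the times $s_0$ and $s_1$. Applying (W3) to $u_j-u'$ completes the induction and proves (i).

For (ii), let $\tilde u$ be the solution obtained by deleting $u^\gamma(s_0)$ from the initial state. By (i), applied to $\Gamma\setminus\{\gamma\}$, the state $\tilde u(s_1)$ has no component on $\gamma$. The claim now follows from \eqref{eq:lin}.
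\end{proof}

\subsection{The resonant kick}
In this subsection, $\gamma_1,\dots,\gamma_4$ pass through a point $x_0$ at time $0$ with momenta \eqref{eq:rect}. We fix $r_0>0$ small enough. In particular, $0$ is the only irregular time in $[-r_0,r_0]$. For families $w_j$ on $M$, put $a_j(s):=U(s)w_j$ and
\[\mathcal T(w_1,w_2,w_3):=\int_{-r_0}^{r_0}U(-s)\big[a_1\,\bar a_2\,|a_3|^{p-3}a_3\big]\,ds.\]

\begin{lemma}[Surjectivity of the resonant product]\label{lem:surj}
For every $\rho_1>0$ there is $\rho>0$ with the following property. If $w$ is $\rho$-close to $\gamma_4$ at time $0$, there are families $w_j$, $\rho_1$-close to $\gamma_j$ at time $0$, such that $\mathcal T(w_1,w_2,w_3)\equiv w$.
\end{lemma}

\begin{proof}
Use normal coordinates centred at $x_0$. Let $\chi$ be a cut-off with small support and $\chi(0)=1$, and set
\[w_2:=\chi e^{i(\xi_2\cdot x-|x|^2/2)/h},\qquad w_3:=\chi e^{i(\xi_3\cdot x+|x|^2/2)/h}.\]
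These are $\rho_1$-close to $\gamma_2$ and $\gamma_3$ if the support of $\chi$ is small. For $|s|\le r_0$, the WKB method gives $a_j\equiv b_je^{i\phi_j/h}$, with classical symbols $b_j$ and $\partial_s\phi_j+|\nabla_g\phi_j|^2=0$. Hence
\[\bar a_2|a_3|^{p-3}a_3\equiv c\,e^{i\Psi/h},\qquad\Psi:=\phi_3-\phi_2,\]
where $c$ is a classical symbol with $c(0,0)=1$. Since $\gamma_2$ and $\gamma_3$ meet only at $s=0$, the support of $c$ shrinks to the origin of space-time together with that of $\chi$.

We show that $w_1\mapsto\mathcal T(w_1,w_2,w_3)$ has a microlocal right inverse. By (W1) and Egorov's theorem, this operator sends families microlocalized near $(0,\xi_1)$ to families microlocalized near $(0,\xi_4)$. We may therefore compute it in Fourier variables. Fix a cut-off $\psi$ equal to $1$ near $0$. For $\eta$ near $\xi_1$ or $\xi_4$,
\[U(s)\big[\psi e^{ix\cdot\eta/h}\big]\equiv b(s,x,\eta)e^{i\varphi(s,x,\eta)/h},\qquad\varphi(0,x,\eta)=x\cdot\eta,\]
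where $\varphi$ solves the same eikonal equation. Expand $w_1$ in the functions $\psi e^{ix\cdot\eta/h}$ and pair the result with $\psi e^{ix\cdot\zeta/h}$. Up to multiplication by the Riemannian density, the kernel of our operator is
\begin{equation}\label{eq:kernel}
(2\pi h)^{-d}\iint e^{i\Phi/h}\,\tilde c\,dx\,ds,\qquad\Phi:=\varphi(s,x,\eta)+\Psi(s,x)-\varphi(s,x,\zeta),
\end{equation}
where $\tilde c$ is elliptic at $z:=(s,x)=0$, $(\zeta,\eta)=(\xi_4,\xi_1)$.

At this point $\partial_z\Phi=0$, because \eqref{eq:rect} gives $\xi_1-\xi_2+\xi_3=\xi_4$ and $|\xi_1|^2-|\xi_2|^2+|\xi_3|^2=|\xi_4|^2$. Differentiate the eikonal equation in normal coordinates. We find that the Hessian of $\varphi$ in $z$ vanishes at the origin, and that those of $\phi_2$ and $\phi_3$ are the quadratic forms $-|x-2s\xi_2|^2$ and $|x-2s\xi_3|^2$. Thus the Hessian of $\Phi$ in $z$ is
\[H(z,z)=|x-2s\xi_2|^2+|x-2s\xi_3|^2,\]
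which is positive definite since $\xi_2\ne\xi_3$. By stationary phase, \eqref{eq:kernel} equals $h^{1/2}$ times a kernel of the form (W4), with symbol elliptic at $(\xi_4,\xi_1)$. Its phase $S$ is the critical value of $\Phi$. At $(\xi_4,\xi_1)$ we have $\partial_\zeta S=\partial_\eta S=0$ and
\[\partial_\zeta\partial_\eta S=-\Phi_{\zeta z}H^{-1}\Phi_{z\eta}.\]

It remains to check that this matrix is invertible. Put $X_j:=(1,2\xi_j)$. The map $\Phi_{z\eta}$ is injective and its range is the annihilator of $X_1$. The kernel of $\Phi_{\zeta z}$ is $\R X_4$. So the matrix is invertible if and only if $H(X_1,X_4)\ne0$. We compute
\[H(X_1,X_4)=4(\xi_1-\xi_2)\cdot(\xi_4-\xi_2)+4(\xi_1-\xi_3)\cdot(\xi_4-\xi_3)=8|\beta|^2\ne0.\]
By (W4), the equation $\mathcal T(w_1,w_2,w_3)\equiv w$ has a tempered solution $w_1$ when $\rho$ is small. This solution is $o(1)$-close to $\gamma_1$.
\end{proof}

For integers $\nu\ge1$ and $n\ge p\nu+2$, set
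\begin{equation}\label{eq:orders}
n_3:=\nu,\qquad n_2:=\nu+1,\qquad n_1:=n-(p-1)\nu-1.
\end{equation}
Then $n_1\ge\nu+1$ and $n_1+n_2+(p-2)n_3=n$.

\begin{lemma}[Resonant kick]\label{lem:kick}
Let $n\le J$. Let $\Gamma$ contain $\gamma_1,\dots,\gamma_4$, and assume that no other ray of $\Gamma$ takes part in a collision during $[-r_0,r_0]$. Let $u$ be an uncontrolled formal solution that is $\rho$-close to $\Gamma$ at time $-r_0$, with
\[u^{\gamma_j}(-r_0)=\eps^{n_j}a_j(-r_0)+O(\eps^{n_j+1})\quad(j=1,2,3),\qquad u^{\gamma_4}(-r_0)=O(\eps^n).\]
If $\rho$ is small, then $u(r_0)$ is $o(1)$-close to $\Gamma$, the components $u^{\gamma_j}(r_0)$, $j=1,2,3$, are $O(\eps^\nu)$, the components on the other rays of $\Gamma\setminus\{\gamma_4\}$ are free, and
\[u^{\gamma_4}(r_0)=U(2r_0)u^{\gamma_4}(-r_0)-i\kappa q(q+1)h\,\eps^n\,U(r_0)\mathcal T(w_1,w_2,w_3)+O(\eps^{n+1}).\]
\end{lemma}

\begin{proof}
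Lemma~\ref{lem:prop} gives the closeness and the freeness. It also shows that the solution issued from the four components $u^{\gamma_j}$ and the solution issued from the remaining ones are negligible outside disjoint sets. Their sum is therefore the full solution, and we may assume $\Gamma=\{\gamma_1,\dots,\gamma_4\}$. All the data are then $O(\eps^\nu)$, and so is the solution. By \eqref{eq:lin}, we may also assume $u^{\gamma_4}(-r_0)=0$.

For $I\subset\{1,2,3\}$, let $u^I$ be the solution issued from the components with index in $I$. By Lemma~\ref{lem:prop}, the states $u^{13}(r_0)$, $u^{23}(r_0)$ and $u^3(r_0)$ have no component on $\gamma_4$. So $u^{\gamma_4}(r_0)$ is the $\gamma_4$ component at time $r_0$ of
\[D:=u^{123}-u^{13}-u^{23}+u^3.\]
In the Picard expansion, $D$ collects the terms containing both the first and the second component. Each such term has at least $p$ factors. By \eqref{eq:orders}, $D=O(\eps^n)$, and the coefficient of $\eps^n$ satisfies
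\[D_n(r_0)\equiv-i\kappa h\int_{-r_0}^{r_0}U(r_0-s)\,F''(a_3)(a_1,a_2)\,ds.\]
Here $F''$ is the second real differential of $F(u)=u^{q+1}\bar u^q$, namely
\[F''(a_3)(a_1,a_2)=q(q+1)|a_3|^{p-3}\big(a_3a_1\bar a_2+\bar a_3a_1a_2+a_3\bar a_1a_2\big)+q(q-1)a_3^{q+1}\bar a_3^{\,q-2}\bar a_1\bar a_2.\]
Each of the four terms is microlocalized near a single point over $(0,x_0)$. In the notation of \eqref{eq:nonres}, these points correspond to $(\ell,\ell')=(0,0)$, $(2,0)$, $(0,2)$ and $(-2,2)$. The last three are not characteristic, so by (W2) they contribute negligibly at time $r_0$. The first gives the stated formula.
\end{proof}

\section{Exact controllability from an open set}\label{sec:exact}

We replace $\omega$ by a nonempty open set compactly contained in it. All controls will then be supported in one compact subset of the original set.

\subsection{Realizability of saturated directions}

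\begin{definition}\label{def:sat}
Let $\nu\ge1$. A point $x\in M$ is \emph{$\nu$-saturated} if the following holds. Let $\nu\le n\le J$, let $0$ be regular for a finite set $\Gamma$ of rays, and let $\gamma\in\Gamma$ pass through $x$ at time $0$. For every small enough $r>0$ and every small enough $\delta>0$, there is $\rho>0$ with the property below.

Let $u(-r)$ be a formal state that is $\rho$-close to $\Gamma$, with $u^\gamma(-r)=O(\eps^n)$. Let $w$ be a family that is $\rho$-close to $\gamma$ at time $0$. Then there is a formal control, compactly supported in $(-r,r)\times\omega$, for which $u(r)$ is $\delta$-close to $\Gamma$, the components other than $u^\gamma$ are free on $[-r,r]$, and
\[u^\gamma(r)=U(2r)u^\gamma(-r)+\eps^nU(r)w+O(\eps^{n+1}).\]
\end{definition}

We call this operation a \emph{kick of order $n$} on $\gamma$. Since the equation is autonomous, it can be performed around any regular time at which $\gamma$ passes through a $\nu$-saturated point.

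\begin{lemma}[Direct kicks]\label{lem:direct}
Every point of $\omega$ is $1$-saturated.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\omega)$ equal $1$ near $x$. Take $r$ so small that all times in $[-r,r]$ are regular and $\psi=1$ near $x_\gamma([-r,r])$. Let $\chi(s)$ increase from $0$ to $1$ inside $(-r,r)$, and put $f:=ih^{-1}\eps^n\psi\chi'U(s)w$. For small $\rho$, the linear solution with this force and zero initial state is $\eps^n\chi U(s)w$, up to a negligible family. Lemma~\ref{lem:prop} gives the closeness and the freeness. Without $f$ and without $u^\gamma(-r)$, the final state has no component on $\gamma$. So \eqref{eq:lin} gives the formula for $u^\gamma(r)$.
\end{proof}

\begin{proposition}[Saturation step]\label{prop:step}
If every point of an open set $\Omega$ is $\nu$-saturated, then every point of $\mathcal S(\Omega)$ is $(p\nu+2)$-saturated.
\end{proposition}

\begin{proof}
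Let $x\in\mathcal S(\Omega)$, and let $n\ge p\nu+2$, $J$, $\Gamma$, $\gamma_4:=\gamma$ and $r$ be as in Definition~\ref{def:sat}, with all times in $[-r,r]$ regular. Take $\gamma_1,\gamma_2,\gamma_3$ and $r'$ from Lemma~\ref{lem:thin}, and $n_1,n_2,n_3$ from \eqref{eq:orders}.

\smallskip
\noindent\emph{The schedule.} We perform the following operations. At each moment, the rays in use are those of $\Gamma$, together with the $\gamma_j$ whose creation has begun and whose destruction is not complete.
\begin{enumerate}
\item During $(-r,-r')$, we create a component on $\gamma_1$ by a kick of order $n_1$. During $(-r',0)$, we create components on $\gamma_2$ and $\gamma_3$ by kicks of orders $n_2$ and $n_3$. These kicks are chosen so that $u^{\gamma_j}=\eps^{n_j}U(s)w_j+O(\eps^{n_j+1})$, for families $w_j$ to be specified.
\item On a short interval $[-r_0,r_0]$, we use no control and apply Lemma~\ref{lem:kick}. Afterwards, the components on $\gamma_1,\gamma_2,\gamma_3$ are $O(\eps^\nu)$.
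\item During $(0,r')$, we destroy the components on $\gamma_2$ and $\gamma_3$. During $(r',r)$, we destroy the component on $\gamma_1$. Each destruction consists of successive kicks of orders $\nu,\nu+1,\dots,J$, each cancelling the lowest remaining coefficient. The component is then negligible, and its ray is discarded.
\end{enumerate}

Each $\gamma_j$ stays in $\Omega$ during an open set of times, and only finitely many times are irregular for $\Gamma\cup\{\gamma_1,\gamma_2,\gamma_3\}$. By Lemma~\ref{lem:thin}(b), we can therefore place all the kicks at points of $\Omega$, in pairwise disjoint intervals of regular times. We then choose $r_0$ so that $[-r_0,r_0]$ avoids these intervals and Lemma~\ref{lem:kick} applies.

Between operations we use no control. On these intervals, no three rays in use share a position. For $|s|\le r'$ this is Lemma~\ref{lem:thin}(c). For $|s|>r'$ it holds because only $\gamma_1$ is added to $\Gamma$. So Lemma~\ref{lem:prop} applies, and all components are free there. The schedule depends only on $\Gamma$, $r$, $n$ and $J$.

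\smallskip
\noindent\emph{The radii.} The schedule has finitely many steps. Each step has the following form: for any prescribed closeness of its output, it suffices that its inputs be close enough to the rays. Starting from $\delta$ and going backwards, we obtain $\rho_1>0$ such that all the steps are valid whenever $u(-r)$ and the $w_j$ are $\rho_1$-close to their rays. Lemma~\ref{lem:surj} then provides $\rho\le\rho_1$ such that, for every $w$ that is $\rho$-close to $\gamma_4$, we can choose such $w_j$ with
\[-i\kappa q(q+1)h\,\mathcal T(w_1,w_2,w_3)\equiv w.\]

The components on $\Gamma\setminus\{\gamma_4\}$ are free at every step. The component on $\gamma_4$ is free at every step except (2), where it gains $\eps^nU(r_0)w+O(\eps^{n+1})$. This is the required kick.
\end{proof}

\begin{proposition}[Formal controllability of low frequencies]\label{prop:formal}
There exist $\nu\ge1$ and $S,\rho_0>0$ with the following property, for $J=\nu$. Consider the family of all $w\in L^2$ with $\|w\|_0\le1$ and $w=\mathbf 1_{\{h\Lambda\le\rho_0\}}w$. There is a formal control, compactly supported in $(0,S)\times\omega$, whose formal solution with $u(0)=0$ satisfies $u(S)\equiv\eps^\nu w$. The coefficients of the control and of the solution are tempered, uniformly in $w$.
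\end{proposition}

\begin{proof}
By Lemma~\ref{lem:direct} and Propositions~\ref{prop:step} and~\ref{prop:exhaust}, there is $\nu$ such that every point of $M$ is $\nu$-saturated. For each $x$, apply Definition~\ref{def:sat} with $n=J=\nu$, with the zero state, and with $\Gamma$ reduced to the ray at rest at $x$. This gives a duration $2r_x$ and a radius $\rho_x$.

Choose finitely many points $x_l$ and a partition of unity $(\psi_l)$ such that the zero section over $\operatorname{supp}\psi_l$ is within $\rho_{x_l}/2$ of $(x_l,0)$. Place the corresponding time intervals one after the other in $[0,S]$, and let $s_l$ be their centres. We have $\WF(w)\subset\{|\xi|\le\rho_0\}$. So, if $\rho_0$ is small, Egorov's theorem shows that $U(s_l-S)(\psi_lw)$ is $\rho_{x_l}$-close to the ray at rest at $x_l$. We create this family during the $l$-th interval. The result of the earlier kicks is $O(\eps^\nu)$, so by \eqref{eq:lin} it evolves linearly modulo $\eps^{\nu+1}$. The final state is $\eps^\nu\sum_l\psi_lw=\eps^\nu w$. Uniformity holds because $w$ is one of the parameters of the family.
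\end{proof}

\subsection{From formal to exact solutions}
We return to the time $t$, and $\eps$ is now a positive number. Set $\Pi_h:=\mathbf 1_{\{h\Lambda>\rho_0\}}$.

\begin{lemma}[One step]\label{lem:one}
There is $C_0\ge1$ such that the following holds for each $k>d/2$. Let $v\in H^k$, $\eps:=\|v\|_k^{1/\nu}$ and $h\in(0,1]$. Assume that $\eps$ is small enough, depending on $k$, and that $\eps^{1/2}\le h^{C_0+k}$. Then there is $f\in C_c^\infty((0,hS)\times\omega)$ with
\begin{equation}\label{eq:fbound}
\|f\|_{C^j}\le C_j\eps h^{-C_0-2j}\qquad(j\ge0),
\end{equation}
such that the solution with $u(0)=v$ satisfies $\|u(t)\|_k\le C\eps^{1/2}$ on $[0,hS]$. Moreover, for all $j\ge k$ with $v\in H^j$ and all $N$,
\begin{equation}\label{eq:one}
\|u(hS)-e^{-ihSA}\Pi_hv\|_j\le C_j\eps\|v\|_j+C_j\eps^{\nu+1}h^{-C_0-j}+C_{j,N}\,\eps h^N.
\end{equation}
\end{lemma}

\begin{proof}
If $v=0$, take $f=0$. Otherwise apply Proposition~\ref{prop:formal} to $w:=-\eps^{-\nu}e^{-ihSA}(1-\Pi_h)v$, and evaluate the formal control and solution at the number $\eps$. We obtain a force $f$ and a function $\tilde u$ with $\tilde u(0)=0$. The function $\tilde u$ solves \eqref{eq:NLS} up to a defect $\mathcal D$, formed by the terms of degree greater than $\nu$ in $\kappa F(\tilde u)$. For a suitable $C_0$, temperedness gives \eqref{eq:fbound} and
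\[\|\tilde u\|_j\le C_j\eps h^{-C_0-j},\qquad\|\mathcal D\|_j\le C_j\eps^{\nu+1}h^{-C_0-j},\qquad\|\tilde u(hS)-\eps^\nu w\|_j\le C_{j,N}\,\eps h^N.\]

Write $u=\tilde u+y$. Then $y(0)=v$ and
\[i\partial_ty=Ay+\kappa\big(F(\tilde u+y)-F(\tilde u)\big)+\mathcal D.\]
As long as $\|y\|_k\le2\eps^\nu$, we have $\|\tilde u\|_{L^\infty}+\|y\|_{L^\infty}\le C\eps^{1/2}$. The tame product estimate $\|v_1v_2\|_j\le C_j(\|v_1\|_j\|v_2\|_{L^\infty}+\|v_1\|_{L^\infty}\|v_2\|_j)$ and $p\ge3$ then give
\[\|F(\tilde u+y)-F(\tilde u)\|_j\le C_j\big(\eps\|y\|_j+\eps^{\nu+1}h^{-C_0-j}\big).\]
By Gronwall's inequality,
\[\|y(t)-e^{-itA}v\|_j\le C_j\big(\eps\|v\|_j+\eps^{\nu+1}h^{-C_0-j}\big).\]
For $j=k$, the right-hand side is at most $C\eps^{\nu+1/2}$. The assumption $\|y\|_k\le2\eps^\nu$ therefore holds on all of $[0,hS]$ when $\eps$ is small. Since $e^{-ihSA}v+\eps^\nu w=e^{-ihSA}\Pi_hv$, estimate \eqref{eq:one} follows.
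\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
If $u$ solves \eqref{eq:NLS} with force $f$, then $\bar u(T-t)$ solves it with force $\bar f(T-t)$. It therefore suffices to steer $u_0$ to $0$ in a time at most $T/2$. We may assume $\mathsf e>0$. Set
\[\lambda:=1+\frac1{4\nu},\qquad a:=2\nu(C_0+2k),\qquad h_0:=\mathsf e^{1/a},\qquad h_{n+1}:=h_n^\lambda,\]
and choose $\sigma\ge k$ with $\sigma(1-1/\lambda)-k-C_0\ge\lambda a+1$. If the constant $c$ in the statement is small, then $h_0$ is small and $T_*:=S\sum_nh_n\le Ch_0\le T/2$.

\smallskip
\noindent\emph{The iteration.} Starting from $v_0:=u_0$, we apply Lemma~\ref{lem:one} repeatedly. At step $n$ we use $v=v_n$ and $h=h_n$, and we call the final state $v_{n+1}$. Put $e_n:=\|v_n\|_k$ and $\eps_n:=e_n^{1/\nu}$. We claim that
\begin{equation}\label{eq:ind}
e_n\le h_n^a\qquad\text{for all }n.
\end{equation}
This holds for $n=0$. Suppose that it holds up to $n$. Then $\eps_l^{1/2}\le h_l^{C_0+2k}$ for $l\le n$, so the lemma applies at these steps, and $\sum_{l\le n}\eps_l\le1$. For $j\ge k$ with $u_0\in H^j$, estimate \eqref{eq:one} gives
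\[\|v_{l+1}\|_j\le(1+C_j\eps_l)\|v_l\|_j+C_j\eps_lh_l^{-C_0-j}.\]
Iterating, and using $h_{n-1}=h_n^{1/\lambda}$, we get $\|v_n\|_j\le C_j(1+\|u_0\|_j)h_n^{-(C_0+j)/\lambda}$. We also have $\|\Pi_{h_n}v_n\|_k\le(h_n/\rho_0)^{j-k}\|v_n\|_j$. Hence \eqref{eq:one}, now with index $k$, yields
\begin{equation}\label{eq:rec}
e_{n+1}\le Ce_n^{1+1/(2\nu)}+C_j(1+\|u_0\|_j)\,h_n^{\,j(1-1/\lambda)-k-C_0}.
\end{equation}
Take $j=\sigma$. Since $a\ge4\nu$, we have $a(1+1/(2\nu))\ge\lambda a+1$. So $e_{n+1}\le Ch_n^{\lambda a+1}\le h_{n+1}^a$ when $h_0$ is small, which proves \eqref{eq:ind}.

By \eqref{eq:fbound}, the $n$-th control has $C^k$ norm at most $Ch_n^{a/(2\nu)}$. These controls are compactly supported in consecutive open time intervals. Their concatenation, extended by zero after $T_*$, is thus a $C^k$ function with norm at most $C\mathsf e^{1/(2\nu)}$. On the $n$-th interval $\|u\|_k\le C\eps_n^{1/2}$, which tends to zero. So $u(T_*)=0$, and the solution stays at $0$ afterwards.

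\smallskip
\noindent\emph{Smooth data.} If $u_0$ is smooth, \eqref{eq:rec} holds for every $j$. Therefore $e_{n+1}\le Ce_n^{1+1/(2\nu)}+O(h_{n+1}^\infty)$. A bound $e_n=O(h_n^b)$ then implies $e_n=O(h_n^{b'})$, where $b'/b=(1+1/(2\nu))/\lambda>1$. It follows that $\eps_n=O(h_n^\infty)$. By \eqref{eq:fbound}, all derivatives of $f$ tend to zero as $t\to T_*$, so $f$ is smooth. The solution is smooth by persistence of regularity.
\end{proof}

\section{The cost of finite-dimensional control}\label{sec:cost}

In the setting of Theorem~\ref{th:cost}, put $N:=8R/(\eps T)\ge8$. The constants $C$ depend only on $M,g,W,\kappa,p,V$ and $k$, and multiplicative constants are absorbed into powers of $N$.

\subsection{Fourier synthesis along an embedding}

\begin{lemma}\label{lem:fourier}
There are $K\in C^\infty_c((\frac14,\frac34);\R^m)$ and $b\in C_c^\infty((0,1);\C)$ with $\|K\|_{C^2}+\|b\|_{L^\infty}\le N^C$ and
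\[\Big\|u_1-u_0-\int_0^1b(\tau)e^{iK(\tau)\cdot V}\,d\tau\Big\|_k\le\frac\eps2.\]
\end{lemma}

\begin{proof}
Let $w:=\mathbf 1_{\{\Lambda\le N\}}(u_1-u_0)$. Then $\|u_1-u_0-w\|_k\le2R/N^2\le\eps/4$ and $\|w\|_{C^{k+m+1}}\le N^C$. Using a tubular neighbourhood of $V(M)$ and a cut-off, write $w=\tilde w\circ V$, where $\tilde w$ is supported inside a fixed cube of $\R^m$ and $\|\tilde w\|_{C^{k+m+1}}\le N^C$. Truncating the Fourier series of $\tilde w$ at frequency $N'$ gives an error at most $N^C/N'$ in $C^k$. Hence
\[\Big\|w-\sum_lc_le^{iK_l\cdot V}\Big\|_k\le\frac\eps4,\]
where the number of terms, the $|c_l|$ and the $|K_l|$ are at most $N^C$. Choose a path $K$ that equals $K_l$ on an interval $I_l$ of length $N^{-C}$, with the $I_l$ disjoint and separated by $N^{-C}$. Let $b$ be a sum of bumps supported in the $I_l$, with integrals $c_l$.
\end{proof}

\subsection{A rotating control}
We prove a stable form of Theorem~\ref{th:cost}. For a continuous $E$-valued path $\beta$, the equation with force $\eta+\partial_t\beta$ is understood as an equation for $u+i\beta$.

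\begin{proposition}\label{prop:rot}
There are $T'\le T$ and $\eta\in C_c^\infty((0,T');E)$ with $\|\eta\|_{L^\infty}\le N^C$ such that the following holds. If $\beta\in C([0,T'];E)$, $\beta(0)=0$ and $\|\beta\|_{L^\infty}\le N^{-C}$, then the solution with $u(0)=u_0$ and force $\eta+\partial_t\beta$ exists on $[0,T']$ and satisfies $\|u(T')-u_1\|_k<\eps$.
\end{proposition}

\begin{proof}
\emph{The control.} Fix $\chi\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[\frac14,\frac34]$. Let $L$ and $\mu$ be large parameters, with $L\int_0^1\chi^{2q}\in2\pi\mathbb Z$. With $\varsigma:=\operatorname{sgn}\kappa$, set
\[T':=\frac{L^{1-4q}}{(q+1)|\kappa|},\qquad\varphi:=L^2\chi\Big(1+\frac{\varsigma}{2qL}K'\cdot V\Big),\qquad\vartheta(\tau):=\varsigma L\int_0^\tau\chi^{2q}.\]
We use the time $\tau=t/T'\in[0,1]$, and define
\[\zeta:=e^{i\mu\tau}\varphi,\qquad\eta:=\frac{i}{T'}\big(\partial_\tau\zeta+e^{-i\vartheta}b\big).\]
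The control $\eta$ takes values in $E$. Assume that $L$ exceeds a large fixed power of $N$. Then $\|\varphi\|_{C^{k+2}(M)}\le CL^2$. Since $\chi=1$ on the support of $K$,
\begin{equation}\label{eq:Phi}
\Phi:=T'\kappa(q+1)\varphi^{2q}=\vartheta'+K'\cdot V+O(N^C/L)\qquad\text{in }C^{k+2}(M).
\end{equation}

Write $u=\zeta-i\beta+y$, and expand $F$ around $\zeta$. We obtain $y(0)=u_0$ and
\begin{equation}\label{eq:y}
i\partial_\tau y=(T'A+\Phi)y+e^{2i\mu\tau}G_2\,\bar y+e^{i\mu\tau}G_1+ie^{-i\vartheta}b+\mathcal Q,
\end{equation}
where $G_2:=\frac q{q+1}\Phi$ and $G_1:=T'(A\varphi+\kappa\varphi^p)$ vanish near $\tau=0$ and $\tau=1$. The remainder $\mathcal Q$ consists of the terms that are at least quadratic in $y$, and of those containing $\beta$. If $\|y\|_k\le L$ and $\|\beta\|_{L^\infty}\le1$, then
\[\|\mathcal Q\|_k\le CL^{-1}\|y\|_k^2+L^C\|\beta\|_{L^\infty}.\]

We compare $y$ with
\[z_*(\tau):=e^{-i\vartheta(\tau)-iK(\tau)\cdot V}\Big(u_0+\int_0^\tau b\,e^{iK\cdot V}\,d\tau'\Big),\]
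which solves $i\partial_\tau z_*=(\vartheta'+K'\cdot V)z_*+ie^{-i\vartheta}b$. We have $\|z_*\|_{k+2}\le N^C$, uniformly in $L$ and $\mu$. We argue on the largest interval on which $\|y-z_*\|_k\le1$.

\smallskip
\noindent\emph{Removal of the oscillating terms.} For $\mu$ large and $T'\le1$, the operator $\mathcal R:=\frac12(\mu+T'A)^{-1}$ satisfies
\[\|\mathcal R\|_{H^k\to H^k}\le C\mu^{-1},\qquad\|T'\mathcal R\|_{H^k\to H^{k+1}}\le C\mu^{-1/2}.\]
Here the sign of $\mu$ matters: a rotation in the opposite direction would resonate with the spectrum of $A$. Set
\[z:=y+\mu^{-1}e^{i\mu\tau}G_1+e^{2i\mu\tau}G_2\,\mathcal R\bar y,\]
so that $\|z-y\|_k\le L^C/\mu$, and apply $i\partial_\tau-T'A$ to $z$. The first corrector cancels $e^{i\mu\tau}G_1$. For the second, \eqref{eq:y} shows that $i\partial_\tau\bar y+T'A\bar y$ is bounded by $L^C$ in $H^k$. Therefore, up to $O(L^C/\mu)$ in $H^k$,
\[(i\partial_\tau-T'A)\big(e^{2i\mu\tau}G_2\mathcal R\bar y\big)=-e^{2i\mu\tau}\Big(G_2(2\mu+2T'A)\mathcal R\bar y+T'[A,G_2]\mathcal R\bar y\Big).\]
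The first term on the right cancels $e^{2i\mu\tau}G_2\bar y$. The second is $O(L^C\mu^{-1/2})$ in $H^k$, since $[A,G_2]$ has order one. Together with \eqref{eq:Phi}, this gives
\[i\partial_\tau z=(T'A+\vartheta'+K'\cdot V)z+ie^{-i\vartheta}b+\mathcal E,\qquad\|\mathcal E\|_k\le\frac{N^C}L+L^C\big(\mu^{-1/2}+\|\beta\|_{L^\infty}\big).\]

\smallskip
\noindent\emph{Conclusion.} The propagator of $T'A+\vartheta'+K'\cdot V$ is unitary on $L^2$. The commutator $[\Lambda^j,V_l]$ has order $j-1$, so its solutions satisfy $\frac d{d\tau}\|\cdot\|_j\le N^C\|\cdot\|_{j-1}$. By induction on $j$, its norm on $H^k$ is at most $N^C$ on $[0,1]$. The difference $z-z_*$ vanishes at $\tau=0$ and has source $\mathcal E+T'Az_*$. Since $T'\le C/L$, we conclude that
\[\|y-z_*\|_k\le\frac{N^C}L+L^C\big(\mu^{-1/2}+\|\beta\|_{L^\infty}\big),\]
with $C$ independent of $L$ and $\mu$.

Choose $L$ comparable to a large fixed power of $N$, then $\mu$ equal to a large fixed power of $L$, and require $\|\beta\|_{L^\infty}\le1/\mu$. The right-hand side is then at most $1/N$. So the solution exists on $[0,1]$ and the estimate holds throughout. Moreover, $T'\le1/N\le T$ and $\|\eta\|_{L^\infty}\le N^C$. At $\tau=1$ we have $\zeta=0$, $K=0$ and $\vartheta\in2\pi\mathbb Z$. Lemma~\ref{lem:fourier} gives $\|u(T')-u_1\|_k\le\eps/2+2/N<\eps$.
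\end{proof}

Theorem~\ref{th:cost} is the case $\beta=0$.

\section{Global controllability and stochastic consequences}

\begin{proof}[Proof of Theorem~\ref{th:global}]
Let $\sigma_0,a,\theta$ be given by Theorem~\ref{th:local} for the index $k$, and put $\sigma:=\sigma_0+2$. Apply Theorem~\ref{th:cost} with index $\sigma_0$, target $0$, time $T/4$ and precision $c'T^a\eps^{1/\theta}$, where $c'$ is a small constant. The cost has the form \eqref{eq:cost}. Theorem~\ref{th:local} then steers the resulting state to $0$ in time $T/4$, with a force of $C^k$ norm at most $\eps$.

Do the same with $\bar u_1$ and reverse time. The space $E$ is stable under conjugation, so this steers $0$ to $u_1$ in a time at most $T/2$. Between the two phases, the solution rests at $0$. Each force is compactly supported in its own open time interval, so the concatenation has the stated regularity.
\end{proof}

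\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $T'$, $\eta$ and $\varrho:=N^{-C}$ be given by Proposition~\ref{prop:rot}. The solution enters the target ball at time $T'$ on the event
\[\mathcal A:=\Big\{\sup_{t\le T'}\Big\|\mathcal B(t)-\int_0^t\eta\Big\|_{L^2}\le\varrho\Big\}.\]
The Cameron--Martin formula and Jensen's inequality, applied to a symmetric ball, give
\[\mathbb P(\mathcal A)\ge e^{-\frac12\|\eta\|^2_{L^2(0,T';E)}}\,\mathbb P\Big(\sup_{t\le1}\|\mathcal B(t)\|_{L^2}\le\varrho\Big).\]
By the small-ball estimate for finite-dimensional Brownian motion, the last probability is at least $e^{-C/\varrho^2}$. Hence $\mathbb P(\mathcal A)\ge\exp(-N^C)$.
\end{proof}

\end{document}
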